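# What a sample reveals about rare species: a sampling theorem, and optimal estimation of the Pitman–Yor type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what $n$ observations from a discrete distribution reveal about probabilities of order $1/(n\log n)$. They reveal the transform $\sum_j p_j\cos(\theta\sqrt{p_j\,n\log n})$ on the band $0\le\theta\le2$, in the weak sense, and nothing else. This gives the exact limiting minimax risk of every weakly continuous functional at that scale. For example, estimating the number of species to within $\varepsilon k$, when all probabilities are at least $1/k$, takes $(1+o(1))\frac{k}{4\log k}\log^2\frac1{2\varepsilon}$ observations.

We then find the minimax rate for the type $\sigma$ of a power-law population, across the range of second-order conditions. There is a phase transition. On one side the rate is polynomially faster than the Pitman–Yor rate $n^{-\sigma/2}$. On the other side the band limit determines both the rate and the exact constant. We deduce the exact horizon for predicting unseen species under a power law.

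## 1. Introduction and results

Let $X_1,\dots,X_n$ be a sample from a discrete distribution $P=(p_j)$. Species labels carry no information, so an estimator is a possibly randomised function of the partition generated by the sample. Let $K_n$ be the number of distinct species seen. Let $U_{n,m}=K_{n+m}-K_n$ be the number of new species in $m$ further draws.

### 1.1 Previous results

**With a power law.** Put $\alpha_P(u)=\#\{j:p_j\ge1/u\}$ and suppose that
$$|\alpha_P(u)-(cu)^\sigma|\le Cu^\beta\quad(u\ge1),\qquad 0\le\beta<\sigma<1.\tag{1}$$
The exponent $\sigma$ is the quantity estimated by the type parameter of a Pitman–Yor process. It governs predictions of new species and the Pitman–Yor likelihood ratio in the forensic rare type match problem.

Franssen and van der Vaart [FV] proved asymptotic normality and a Bernstein–von Mises theorem for the Pitman–Yor estimators. Their rate is $n^{-\sigma/2}$, around a centre depending on $n$, and they also allow a slowly varying factor in (1).

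Favaro and Naulet [FN] treated the remainder $u^{\sigma/2}\sqrt{\log eu}$. They bounded the minimax error between $n^{-\sigma/2}/\log n$ and $n^{-\sigma/2}\sqrt{\log n}$, and predicted $U_{n,m}$ consistently for $\log(m/n)\ll n^{\sigma/2}/\sqrt{\log n}$. Simpler estimators with comparable rates are studied in [CK, E].

**Without a power law.** Valiant and Valiant [VV1] discovered that a sample carries information down to probabilities of order $1/(n\log n)$.

Let $n^*(k,\varepsilon)$ be the sample size needed to estimate the support size to within $\varepsilon k$, with probability $0.9$, when all nonzero $p_j$ are at least $1/k$. Wu and Yang [WY] showed that $n^*$ has order $\frac{k}{\log k}\log^2\frac1\varepsilon$. For small $\varepsilon$ their bounds on the constant are $1/(2e^2)$ and $1/2.494$.

Orlitsky, Suresh and Wu [OSW] showed that $U_{n,m}/m$ can be predicted up to $m$ of order $n\log n$. Polyanskiy and Wu [PW] found the rate for fixed $m/n$ up to logarithms. These results locate the scale $n\log n$ but do not identify the information available at that scale.

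### 1.2 The sampling theorem

Let $u=u_n\sim n\log n$, and describe $P$ by the probability measure
$$\mu_P=\sum_jp_j\,\delta_{up_j}.$$
For $a\ge0$, let $\mathcal M_a$ be the compact space of probability measures on $[a,\infty]$, with the weak topology. Let $\mathcal P_n(a)=\{P:\mu_P\in\mathcal M_a\}$, so that $\mathcal P_n(0)$ contains every discrete distribution. Define
$$\hat\mu(\theta)=\int_{[0,\infty)}\cos(\theta\sqrt x)\,\mu(dx),\qquad \mu\approx\nu\iff\hat\mu=\hat\nu\text{ on }[0,2].$$

Let $\mathcal B_\xi$ be the space of real entire functions $G$ such that $\|G\|=\sup_{x\ge0}|G(x)|<\infty$ and $G(z^2)$ has exponential type at most $2\sqrt\xi$. Write $\mathcal B=\mathcal B_1$. "Whp" means with probability tending to one.

**Theorem 1.** Fix $a\ge0$.

**(a)** For each $\chi\in C_c^\infty(0,2)$, the quantity $\int\chi\hat\mu_P$ can be estimated consistently, uniformly over all $P$.

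**(b)** Let $\mu\approx\nu$ in $\mathcal M_a$. There are random distributions $P_n^\pm$, whp in $\mathcal P_n(a)$, such that $\mu_{P_n^+}\to\mu$ and $\mu_{P_n^-}\to\nu$ in probability, while the total variation distance between the laws of the two sample partitions tends to zero.

**(c)** Let $\Psi:\mathcal M_a\to\mathbb R$ be continuous. For each $q\ge1$,
$$\inf_{\hat\Psi}\sup_{P\in\mathcal P_n(a)}\big(E|\hat\Psi-\Psi(\mu_P)|^q\big)^{1/q}\ \longrightarrow\ R:=\tfrac12\max_{\mu\approx\nu}|\Psi(\mu)-\Psi(\nu)|.$$
Some estimator has error at most $R+o(1)$ whp, uniformly in $P$. Every estimator has error at least $R-o(1)$ with worst-case probability at least $\frac12-o(1)$. If $\Psi(\mu)=\int\psi\,d\mu$, then
$$R=\inf_{G\in\mathcal B}\ \sup_{a\le x<\infty}|\psi(x)-G(x)|.\tag{2}$$

**Corollary 2.**

**(i)** Suppose all nonzero $p_j$ are at least $1/k$, and $n\sim ak/\log k$ with $a>0$. The minimax error for the support size, divided by $k$, tends to $\frac12e^{-2\sqrt a}$. Hence, for each fixed $\varepsilon\in(0,\frac12)$,
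$$n^*(k,\varepsilon)\sim\frac{k}{4\log k}\,\log^2\frac1{2\varepsilon}.$$

**(ii)** If $m\sim\tau n\log n$ with $\tau>0$, the minimax error for $U_{n,m}/m$ over all $P$ tends to
$$\inf_{G\in\mathcal B}\ \sup_{x>0}\Big|\frac{1-e^{-\tau x}}{\tau x}-G(x)\Big|.$$

### 1.3 The type

It is convenient to use the Zipf exponent $s=1/\sigma$. Fix $1<s_-<s_+$. Let $\omega:[1,\infty)\to(0,\infty)$ be continuous, nonincreasing and regularly varying with index $-\rho<0$. Let $\mathcal Z$ be the class of $P$ whose ranked masses satisfy
$$|\log p_j-\log(cj^{-s})|\le\omega(j)\qquad(j\ge1)\tag{3}$$
for some $s\in[s_-,s_+]$ and $c>0$. Both $s$ and $c$ are determined by $P$, and $c\asymp1$.

Up to the values of the constants, (1) is the case $\omega(j)=\omega_0j^{-\rho}$ with $\rho=1-\beta/\sigma$. The condition of [FN] is the case $\omega(j)=\omega_0\sqrt{\log(ej)/j}$.

Put $\ell(y)=\log(1+y\,\omega(y)^2)$. Let $J_n(P)$ be the largest solution $J$ of the equation below, and define the rate $r_n$:
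$$J^s=c\,n\,\ell(J),\qquad r_n=r_n(P)=\omega(J_n(P)).\tag{4}$$
Call $\omega$ *smooth* if $j\omega(j)^2$ is bounded, and *rough* if $j\omega(j)^2\to\infty$.

In the rough case we identify the constant too. Let $\mathcal Q$ consist of the $Q\in\bigcup_{\xi<1}\mathcal B_\xi$ that decay faster than every power on $[0,\infty)$. Put $\phi_Q(v)=v^{-s}Q(v^{-s})$. Let $\mathcal E$ be the set of pairs $(b_0,b_1)$ such that
$$\Big|\int_0^\infty\phi_Q(v)(b_0+b_1\log v)\,dv\Big|\le\int_0^\infty|\phi_Q(v)|\,v^{-\rho}\,dv\qquad\text{for all }Q\in\mathcal Q.\tag{5}$$
Define $\kappa(s,\rho)=\max\{b_1:(b_0,b_1)\in\mathcal E\}$. We show in §5.1 that $0<\kappa<\infty$.

**Theorem 3.** In both cases, $r_n$ is the minimax rate for estimating $s$. More precisely, let $s_0\in[s_-,s_+]$, with $s_0$ interior in the lower bounds. Consider sequences $P_n\in\mathcal Z$ with $s(P_n)\to s_0$.

**(a) Smooth case.** There is an estimator with $|\hat s-s|=O_P(r_n)$ along every such sequence. There is $\varepsilon>0$ such that every estimator, along some such sequence, has error at least $\varepsilon r_n$ with probability at least $1/3$ for large $n$.

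**(b) Rough case.** Put $\kappa=\kappa(s_0,\rho)$ and let $\varepsilon>0$. There is an estimator with $|\hat s-s|\le(\kappa+\varepsilon)r_n$ whp along every such sequence. Every estimator, along some such sequence, has error at least $(\kappa-\varepsilon)r_n$ with probability at least $\frac12-o(1)$.

The estimators depend only on $\omega$ and $s_\pm$.

Solving (4) gives the following rates.

| Envelope $\omega(j)$ | Minimax rate $r_n$ |
|---|---|
| $\omega_0j^{-\rho}$, $\rho\ge\frac12$ | $\asymp n^{-\rho/(2\rho+s-1)}$ |
| $\omega_0\sqrt{\log(ej)/j}$ | $\asymp\sqrt{\log n}\,(n\log\log n)^{-\sigma/2}$ |
| $\omega_0j^{-\rho}$, $\rho<\frac12$ | $\sim\omega_0\big((1-2\rho)\,\sigma c\,n\log n\big)^{-\rho\sigma}$ |

For $\rho>\frac12$ the rate is polynomially faster than $n^{-\sigma/2}\asymp K_n^{-1/2}$. The second row closes the gap in [FN], and shows that neither bound there is sharp.

**Corollary 4 (prediction horizon).** Let $m\ge n$. There is a predictor with $\hat U/U_{n,m}\to1$ in probability along every sequence in $\mathcal Z$ for which $r_n\log m\to0$.

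Conversely, suppose $r_n\log m\not\to0$ at the pure Zipf law with exponent $s_0\in(s_-,s_+)$. Then, for some $C$, no predictor is consistent in this sense uniformly over $\{P\in\mathcal Z:|s-s_0|\le Cr_n\}$.

**Corollary 5.** Let $\omega(j)=\omega_0j^{-\rho}$ with $\rho\ne\frac12$. The Pitman–Yor empirical Bayes estimator and posterior mean studied in [FV] both miss the minimax rate at a fixed $P\in\mathcal Z$.

We do not treat adaptation to an unknown $\omega$. The constants in Corollary 2(ii) and Theorem 3(b) are given by extremal problems, not in closed form.

**Sources of ideas.** Fitting a population to the frequency counts goes back to [ET, VV1]. Duality between estimators and lower bounds is used in [D, VV2, PW], and [PW] combines it with complex analysis. The new ingredient is the matching pair of Lemmas A and B below. They show that statistics with coefficients of size $e^{t/2+o(t)}$ correspond in the limit exactly to $\mathcal B$.

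## 2. The Poisson experiment

Write $\pi_k(\lambda)=e^{-\lambda}\lambda^k/k!$. Given $t>0$, a species of *size* $x$ is observed a Poisson$(x/t)$ number of times, independently of other species. The *profile* $\Phi=(\Phi_k)_{k\ge1}$ counts the species seen exactly $k$ times.

A *population* is a measure $A$ on $(0,\infty)$ with $\int x\,dA<\infty$. Put $m_k(A)=\int\pi_k(x/t)\,A(dx)$ for $k\ge1$. If $A$ is the counting measure of the sizes, then
$$E\|\Phi-m(A)\|_2^2\le\sum_km_k(A).\tag{6}$$
If the sizes form a Poisson process with intensity $A$, then the $\Phi_k$ are independent Poisson variables with means $m_k(A)$.

**For upper bounds**, put $n'=n-n^{2/3}$ and use only the first Poisson$(n')$ observations. Outside an event of probability $o(1)$, this is the experiment above with sizes $up_j$ and $t=u/n'$, for any $u>0$. We write $m(P)$ for the mean profile.

**For lower bounds**, suppose a random list of sizes $x_j$ has sum at least $t(n+n^{2/3})$ whp. Given the list and the total count, the observations are an i.i.d. sample from $p_j=x_j/\sum_i x_i$. Whp there are at least $n$ of them. Selecting $n$ at random is an operation on the profile alone. It therefore suffices to bound the distance between profile laws.

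We use standard facts about entire functions [B]. For $G\in\mathcal B_\xi$, the Phragmén–Lindelöf theorem gives
$$|G(z^2)|\le\|G\|\,e^{2\sqrt\xi\,|\operatorname{Im}z|}.\tag{7}$$
Fix a rapidly decaying $\Theta\in\mathcal B$ with $\Theta(0)=1$ and $0\le\Theta\le1$ on $[0,\infty)$. For instance, let $\Theta(y^2)$ be the squared Fourier transform of a smooth even density supported in $[-1,1]$.

If $G\in\mathcal B$ and $0<\epsilon<1$, the Paley–Wiener theorem writes $G((1-\epsilon)^2x)\Theta(\epsilon^2x)$ as $\int_0^2\chi(\theta)\cos(\theta\sqrt x)\,d\theta$ with $\chi$ continuous. Letting $\epsilon\to0$ gives
$$\mu\approx\nu\ \Longrightarrow\ \int_{[0,\infty)}G\,d(\mu-\nu)=0\quad\text{for all }G\in\mathcal B.\tag{8}$$

**Lemma A (stability inside the band).** Let $t\ge2$, $0<\epsilon\le t^{-2}$ and $\xi\le1$. Let $F\in\mathcal B_\xi$ with $F(0)=0$. For all populations $A,A'$,
$$\Big|\int F(x)e^{-\epsilon x}\,d(A-A')\Big|\le\frac{e^2}{\epsilon t}\,e^{\xi t/2}\,\|F\|\,\|m(A)-m(A')\|_2.$$

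*Proof.* Put $\delta=\epsilon t$ and $t'=t/(1-\delta)\le t+2$. Expand $e^zF(t'z)=\sum_{k\ge1}g_kz^k/k!$.

On the circle $|z|=k$, with $v=|\operatorname{Im}\sqrt z|$, we have $\operatorname{Re}z=k-2v^2$. By (7),
$$|e^zF(t'z)|\le\|F\|\exp\big(k-2v^2+2v\sqrt{\xi t'}\big)\le\|F\|e^{k+\xi t'/2}.$$
Cauchy's inequality and $k!\le e\sqrt k\,(k/e)^k$ give $|g_k|\le e^2\sqrt k\,e^{\xi t/2}\|F\|$.

Taking $z=(1-\delta)x/t$ yields
$$F(x)e^{-\epsilon x}=\sum_{k\ge1}g_k(1-\delta)^k\pi_k(x/t).$$
Now use Cauchy–Schwarz and $\sum_kk(1-\delta)^{2k}\le\delta^{-2}$. ∎

For $x_0>0$, let $\mathcal B(x_0)=\{G\in\mathcal B:|G|\le1\text{ on }[x_0,\infty)\}$.

**Lemma B (converse).** Let $t\to\infty$ along a sequence. Let $G_t$ be real entire functions with $|G_t|\le1$ on $[x_0,t^3]$ and
$$|G_t(z^2)|\le\exp\big(t/2+o(t)+2(\operatorname{Im}z)^2/t\big)\qquad(|z|^2\le t^3).$$
Then $\sup_{[0,t^3]}|G_t|=O(1)$, and a subsequence converges locally uniformly on $\mathbb C$ to an element of $\mathcal B(x_0)$. Moreover, $\mathcal B(x_0)$ is compact under locally uniform convergence.

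*Proof.* First suppose $|G_t|\le1$ on all of $[0,t^3]$. Consider the rectangle $|\operatorname{Re}z|\le t^{3/2}/2$, $0\le\operatorname{Im}z\le t/2$. On it, $|G_t(z^2)|\le e^{\vartheta t/2}$ with $\vartheta=2+o(1)$.

For large $t$, the function
$$G_t(z^2)\exp(i\vartheta z-8z^2/t^2)$$
has modulus at most $1$ on the bottom edge and at most $e^2$ on the top edge. On the sides it is at most $e^{\vartheta t/2-2t+2}\le e^2$. The maximum principle and evenness give
$$|G_t(z^2)|\le\exp\big(2+\vartheta|\operatorname{Im}z|+8|z|^2/t^2\big)$$
on the rectangle and its reflection. Montel's theorem gives a subsequential limit in $\mathcal B$.

In general, apply this to $G_t/M_t$, where $M_t=\max(1,\sup_{[0,t^3]}|G_t|)$. If $M_t\to\infty$ along a subsequence, the limit vanishes on $[x_0,\infty)$ but has modulus one somewhere in $[0,x_0]$. This is impossible for an entire function, so $M_t$ is bounded.

The same normalisation argument, using (7), shows that $\|G\|$ is bounded on $\mathcal B(x_0)$. Compactness follows from (7) and Montel's theorem. ∎

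Call a population $B$ an *$H$-background* if it gives mass at least $H$ to each interval $[it,(i+1)t)$, $1\le i\le\lceil t^2\rceil$. The next lemma shows that populations which nearly agree on the band become indistinguishable after a small correction.

**Lemma C.** Fix $x_0,\eta>0$ and let $t\to\infty$. Let $A^\pm$ be populations, $B$ an $H$-background and $D>0$, all depending on $t$, with $D^2/H\le e^{t+o(t)}$. Suppose that
$$\limsup\frac1D\int xG_t(x)\,d(A^+-A^-)<\eta\tag{9}$$
whenever, along a subsequence, real entire functions $G_t$ are uniformly bounded on $[0,t^3]$ and converge locally uniformly to an element of $\mathcal B(x_0)$. Assume that $A^\pm$ are supported in $(0,t^3]$.

Then, for large $t$, there are measures $V^\pm$ on $[x_0,t^3]$ such that, with $\Lambda^\pm=A^\pm+V^\pm+B$:

1. $\int x\,d(V^++V^-)\le\eta D$;
2. the profiles of Poisson processes with intensities $\Lambda^\pm$ are within $e\eta/t$ in total variation;
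3. $|\int x\,d(\Lambda^+-\Lambda^-)|\le2\eta t\sqrt H$.

*Proof.* Put $L=D/\sqrt H$. For $k\ge0$ put
$$q_k=\max_{0\le\lambda\le t^2}\pi_k(\lambda),\qquad w_k=\frac1D\int x\,\pi_k(x/t)\,d(A^+-A^-).$$
Let $\mathcal K$ be the set of sequences $\big(\int\pi_k(x/t)\,\beta(dx)+e_k\big)_{k\ge0}$, where $\beta$ is a signed measure on $[x_0,t^3]$ of total variation at most $\eta$, and $\sum e_k^2/q_k\le\eta^2/L^2$. This set is convex, and compact in the product topology.

Suppose $w\notin\mathcal K$ along a subsequence. By separation there is a finitely supported sequence $g$ such that $G_t(x)=\sum g_k\pi_k(x/t)$ satisfies
$$\sum g_kw_k>\eta\Big(\sup_{[x_0,t^3]}|G_t|+L^{-1}\Big(\sum g_k^2q_k\Big)^{1/2}\Big).$$
Normalise the bracket to equal one. For complex $\lambda$ with $|\lambda|\le t^2$, Cauchy–Schwarz gives
$$\Big|\sum g_k\pi_k(\lambda)\Big|\le e^{|\lambda|-\operatorname{Re}\lambda}\sum|g_k|\pi_k(|\lambda|)\le Le^{|\lambda|-\operatorname{Re}\lambda}.$$
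At $\lambda=z^2/t$ the exponent is $2(\operatorname{Im}z)^2/t$. So Lemma B applies, and $\sum g_kw_k>\eta$ contradicts (9).

Hence $w\in\mathcal K$ for large $t$. Take the corresponding $\beta=\beta^+-\beta^-$ and $(e_k)$, and set $V^\pm(dx)=D\beta^\mp(dx)/x$. Assertion 1 holds, and
$$\int x\,\pi_k(x/t)\,d(\Lambda^+-\Lambda^-)=De_k.$$
Summing over $k$, with Cauchy–Schwarz and $\sum q_k\le t^2+2$, gives assertion 3.

The same identity says that
$$m_{k+1}(\Lambda^+)-m_{k+1}(\Lambda^-)=\frac{De_k}{t(k+1)}.$$
Let $\lambda^*$ attain $q_k$, and take $i=\max(1,\lceil\lambda^*\rceil)$. For $\lambda\in[i,i+1)$ we have $\pi_{k+1}(\lambda)\ge e^{-2}q_k/(k+1)$. Thus $m_{k+1}(B)\ge e^{-2}Hq_k/(k+1)$. The squared Hellinger distance between the two product Poisson laws is therefore at most
$$\sum_{k\ge1}\frac{(m_k(\Lambda^+)-m_k(\Lambda^-))^2}{m_k(B)}\le\frac{e^2L^2}{t^2}\sum_{k\ge0}\frac{e_k^2}{q_k}\le\frac{e^2\eta^2}{t^2}.$$
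This gives assertion 2. ∎

The last lemma is a multivariate Poisson approximation of a known kind; compare [R].

**Lemma D.** Consider the joint profile of a Poisson process with finite nonzero intensity $B$ and of fixed species with summable sizes $x_j$. Replacing each fixed species by an independent Poisson$(1)$ number of copies changes the profile law by at most $\sum_ja_j$ in total variation, where
$$a_j=\sum_{k\ge1}\pi_k(x_j/t)^2/m_k(B).$$

*Proof.* We may assume all $a_j\le1$. Adding an independent summand does not increase total variation, so we can replace the species one at a time. It suffices to treat one species.

Let $W$ be the profile of the Poisson process, and write $m_k=m_k(B)$ and $y_k=\pi_k(x_j/t)$. Relative to the law of $W$, the two laws have densities
$$f_1=1+\sum_ky_k(W_k/m_k-1),\qquad f_2=\prod_k(1+y_k/m_k)^{W_k}e^{-y_k}.$$
We have $Ef_1^2=Ef_1f_2=1+a_j$ and $Ef_2^2=e^{a_j}$. Hence $E(f_1-f_2)^2=e^{a_j}-1-a_j\le a_j^2$. ∎

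## 3. Proofs of Theorem 1 and Corollary 2

### 3.1 Upper bounds

Here $t=u/n'\sim\log n$. By (6), the set
$$\mathcal C=\{P'\in\mathcal P_n(a):\|\Phi-m(P')\|_2^2\le n\log n\}$$
contains the true $P$ whp, uniformly in $P$.

For $\chi\in C_c^\infty(0,2)$, let $G_\chi(x)=\int\chi(\theta)\cos(\theta\sqrt x)\,d\theta$. This function decays rapidly, and $xG_\chi\in\mathcal B_\xi$ for some $\xi<1$. Apply Lemma A with $\epsilon=t^{-2}$. For $P',P''\in\mathcal C$ it gives
$$\Big|\int G_\chi(x)e^{-x/t^2}\,d(\mu_{P'}-\mu_{P''})\Big|=O\big(te^{\xi t/2}\sqrt{n\log n}/u\big)=o(1).$$
Also $G_\chi e^{-x/t^2}\to G_\chi$ uniformly, and $\int G_\chi\,d\mu=\int\chi\hat\mu$. Plugging in any element of $\mathcal C$, with $a=0$, proves (a).

Since $\hat\mu$ is continuous, every limit point $(\mu,\nu)$ of such pairs $(\mu_{P'},\mu_{P''})$ satisfies $\mu\approx\nu$. By compactness, the values of $\Psi$ on $\mathcal C$ span an interval of length at most $2R+o(1)$. Its midpoint gives the upper bounds in (c). If $\mathcal C$ is empty, use any fixed value.

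### 3.2 Lower bounds

Put
$$N=n(1+1/\log n),\qquad t=\frac{u}{n(1+2/\log n)}.$$
Restrict $\mu$ and $\nu$ to $[0,\infty)$, and let $\bar\mu^+$ and $\bar\mu^-$ be their images under $x\mapsto\min(\max(x,1/t),t)$. In Lemma C take
$$D=u,\quad A^\pm(dx)=\frac{u}{x}\,\bar\mu^\pm(dx),\quad H=\frac n{t^5},\quad B=H\sum_{i=1}^{\lceil t^2\rceil}\delta_{it},\quad x_0=a+1.$$
Then $D^2/H=e^{t+o(t)}$ and $\int x\,dB=o(u)$.

By dominated convergence and (8), condition (9) holds for every $\eta>0$. So we may apply the lemma with $\eta\to0$ sufficiently slowly. Since $\hat\mu(0)=\hat\nu(0)$, we have $\mu\{\infty\}=\nu\{\infty\}$, and
$$\int x\,d\Lambda^\pm=u\,(1-\mu\{\infty\}+o(1)).$$

Let $\gamma=\min\big(1,(tN-t)/\int x\,d\Lambda^+\big)$, which tends to one. Under the two hypotheses, take a Poisson process with intensity $\gamma\Lambda^\pm$. Add one common species of size
$$tN-\gamma\int x\,d\Lambda^+.$$
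This size is at least $t$, and equals $u(\mu\{\infty\}+o(1))$. Thinning and adding a common species do not increase total variation, so the profile laws are $o(1)$ apart.

By assertion 3 of Lemma C and a variance calculation, the total size under either hypothesis is
$$tN+O_P\big(t\sqrt H+\sqrt{ut^3}\big).$$
Whp it lies between $t(n+n^{2/3})$ and $u$. The normalised masses then satisfy $up_j\ge x_j\ge a$, and $up_j/x_j\to1$.

For continuous $f$ on $[0,\infty]$, the variable $u^{-1}\sum x_jf(x_j)$ has variance $O(t^3/u)$. Its mean tends to $\int f\,d\mu$ or $\int f\,d\nu$, respectively. This proves (b). Applying (b) to a maximising pair gives the lower bounds in (c), by the usual two-hypothesis argument.

To prove (2), let $\mathcal L\subset C[a,\infty]$ be spanned by $1$ and the functions $G_\chi$. The signed measures of norm at most one that annihilate $\mathcal L$ are exactly the measures $(\mu-\nu)/2$ with $\mu\approx\nu$. By Hahn–Banach, $R=\operatorname{dist}(\psi,\mathcal L)$. As $\mathcal L\subset\mathcal B$, the right side of (2) is at most $R$. The reverse inequality follows from (8). ∎

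### 3.3 Proof of Corollary 2

**(i)** Take $u=ak$. The support size divided by $k$ is $\int(a/x)\,d\mu_P$. We evaluate (2) by the classical Chebyshev–Bernstein alternation method.

Put $b=\sqrt a$, $x=a+w^2$ and $E(w)=e^{2iw}(b+iw)^2$. For real $w$,
$$E(w)=xe^{i\varphi(w)},\qquad\varphi(w)=2w+2\arctan(w/b).$$
The even function $(E(w)+E(-w))/2$ is entire in $x$, and equals $2ae^{2b}$ at $x=0$. With $\varepsilon_a=\frac12e^{-2b}$, it follows that
$$G^*(x)=\frac{a-\varepsilon_a(E(w)+E(-w))/2}{x}$$
belongs to $\mathcal B$. For $x\ge a$ we have $a/x-G^*(x)=\varepsilon_a\cos\varphi(w)$. Hence $R\le\varepsilon_a$.

Now let $T(w)=(E(w)-E(-w))/(2i)$. When $\operatorname{Im}w>0$ we have $|E(w)|<|E(-w)|$, so all zeros of $T$ are real. They are the points $w_l$ with $\varphi(w_l)=\pi l$, $l\in\mathbb Z$. Writing $x_l=a+w_l^2$, we have $T'(w_l)=2(-1)^l(x_l+b)$.

On large squares centred at zero, with half-side an odd multiple of $\pi/4$, we have $|T(w)|\gtrsim|w|^2e^{2|\operatorname{Im}w|}$. For $G\in\mathcal B$, we have $|G(a+w^2)|\le\|G\|e^{2|\operatorname{Im}w|}$. The residue theorem applied to $G(a+w^2)/T(w)$ gives
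$$\sum_l\frac{(-1)^lG(x_l)}{x_l+b}=0.$$
Using this for both $G$ and $G^*$,
$$\sum_l\frac{(-1)^l\,(a/x_l-G(x_l))}{x_l+b}=\varepsilon_a\sum_l\frac1{x_l+b}.$$
So $\sup_{x\ge a}|a/x-G(x)|\ge\varepsilon_a$, and $R=\varepsilon_a$. The formula for $n^*$ follows from the probability statements in Theorem 1(c), by solving $\varepsilon_a=\varepsilon$.

**(ii)** Take $u=m/\tau$. We have $|U_{n,m}-K_m|\le n=o(m)$, $\operatorname{Var}K_m\le m$, and $|EK_m-\sum_j(1-e^{-mp_j})|\le1$. Thus, uniformly in $P$,
$$U_{n,m}/m=\int\frac{1-e^{-\tau x}}{\tau x}\,d\mu_P+o_P(1).$$
Both quantities lie in $[0,1]$. Apply Theorem 1(c) with $a=0$. ∎

## 4. Proof of Theorem 3(a)

We use Potter's bounds [BGT, Theorem 1.5.6]. For each $\delta>0$ there is $C$ such that
$$\omega(y)/\omega(x)\le C\,(y/x)^{-\rho}\max(y/x,x/y)^\delta\qquad(x,y\ge1),$$
and one may take $C=2$ when both arguments are large. In both cases of the theorem, $\log J_n\asymp\log n$ and $r_n\log n\to0$, uniformly on $\mathcal Z$.

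In the smooth case, (4) gives $J^{s-1}\asymp n\omega(J)^2$ and $J^s=O(n)$, where $J=J_n$.

**Upper bound.** For $u\le n'$ put $t=u/n'$. With $N_j$ the Poisson counts, let
$$T_u=\sum_{j:N_j\ge1}tN_j(1-t)^{N_j-1}.$$
This is the expected number of singletons after thinning the sample at rate $t$.

With $x=up_j$, the $j$th term has mean $xe^{-x}$ and second moment $(tx+(1-t)^2x^2)e^{-(2-t)x}$. Its variance is therefore at most $t(x+x^3)e^{-x}$. Writing $I=(cu)^\sigma$, we get $\operatorname{Var}T_u=O(tI)$.

Let $f(v)=v^{-s}\exp(-v^{-s})$. By (3) and Potter's bounds,
$$\Big|ET_u-\sum_jf(j/I)\Big|\le C\sum_j\omega(j)\min\big((j/I)^{\rho+1},(j/I)^{-s}\big)=O(I\omega(I)).$$
Extended by zero, $f$ is smooth with integrable derivatives, uniformly in $s$. The Euler–Maclaurin formula gives $\sum_jf(j/I)=\sigma\Gamma(1-\sigma)I+O(I^{-M})$ for every $M$.

Consequently, provided the error terms below tend to zero,
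$$\hat\sigma_u:=\log_2(T_u/T_{u/2})=\sigma+O_P\big(\omega(I)+\sqrt{I^{s-1}/n}\big).\tag{10}$$
The error is $O_P(r_n)$ if $u\asymp J^s$.

To choose $u$, first use (10) with $u=n'$. This gives a pilot estimate $\tilde s\in[s_-,s_+]$ with error $O_P(n^{-\sigma/2})$. Solve $\tilde J^{\tilde s-1}=n\omega(\tilde J)^2$. Since $(\tilde s-s)\log n\to0$ in probability, whp $\tilde J\asymp J$ and $\tilde J^{\tilde s}\asymp J^s$.

Take the largest $u\in\{n'2^{-i}:i\ge0\}$ not exceeding $\tilde J^{\tilde s}$. Whp this is one of boundedly many deterministic values of order $J^s$. A union bound in (10) finishes the proof.

**Lower bound.** This is the two-point argument of Hall and Welsh [HW]. Let $J$ and $r$ be the quantities in (4) for the pure Zipf law with exponent $s_0$. For $\delta=\epsilon r$, normalise the weights
$$w_j=j^{-s_0},\qquad w_j'=j^{-s_0}\min(1,J/j)^\delta.$$
For small fixed $\epsilon$, Potter's bounds give $\delta\log(J/j)\le\omega(j)$ for all $j\le J$. So the second law is in $\mathcal Z$ with exponent $s_0+\delta$. Its rate is of order $r$, because $\delta\log n\to0$.

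The squared Hellinger distance between the two laws is at most
$$C\delta^2\sum_{j>J}j^{-s_0}\log^2(j/J)=O(\delta^2J^{1-s_0})=O(\epsilon^2/n).$$
For small $\epsilon$, the samples are within $1/4$ in total variation, even if ranks are observed. This proves the lower bound. ∎

## 5. Proof of Theorem 3(b)

Now $\rho\le\frac12$, and $\ell$ is slowly varying and tends to infinity.

### 5.1 The constant

The set $\mathcal E$ is closed, convex and symmetric. Take a nonzero $Q\in\mathcal Q$ that is nonnegative on $[0,\infty)$. The functions $Q$ and $Q(\cdot/2)$ give two linearly independent constraints in (5). So $\mathcal E$ is compact and $\kappa<\infty$.

For positivity, let $Q\in\mathcal Q$ and $M=\sup_{[0,1]}|Q|$. The function $Q(y^2)$ is reproduced by convolution with a fixed Schwartz function whose Fourier transform is $1$ on $[-2,2]$. Hence
$$M\le C\int_0^\infty\frac{|Q(y^2)|}{(1+y)^2}\,dy\le C\epsilon M+C_\epsilon\int_0^\infty|Q(y^2)|\,y^{1-2\sigma(1-\rho)}\,dy.$$
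The last integral equals $\frac s2\int|\phi_Q|v^{-\rho}$. Taking $\epsilon$ small gives $M\lesssim\int|\phi_Q|v^{-\rho}$.

Splitting at $v=1$ now gives $\int|\phi_Q\log v|\lesssim\int|\phi_Q|v^{-\rho}$. Thus $\kappa>0$.

### 5.2 Upper bound

Let $\ell_n^*=\inf_{P\in\mathcal Z}\ell(J_n(P))$, which tends to infinity. Let $K=\sum_k\Phi_k$ and
$$\mathcal C=\{P'\in\mathcal Z:\|\Phi-m(P')\|_2^2\le\ell_n^*K\}.$$
The estimator $\hat s$ is the midpoint of the range of $s(P')$ over $\mathcal C$.

For the true $P=P_n$, write $J=J_n$, $r=r_n$, $u=J^s/c$ and $t=u/n'\sim\ell(J)$. Then $Jr^2=e^{t+o(t)}$.

We have $EK\asymp n^\sigma$ and $\operatorname{Var}K\le EK$. By (6), whp $P\in\mathcal C$ and every $P'\in\mathcal C$ satisfies
$$\|m(P')-m(P)\|_2^2\le CtJ.\tag{11}$$
It suffices to show that any two deterministic sequences satisfying (11) have exponents differing by at most $(2\kappa+o(1))r$. We may pass to subsequences freely.

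**Two estimates.** For $Q\in\mathcal Q$, put $F(x)=\int_0^xQ$ and $F_t(x)=F(x)e^{-x/t^2}$. Lemma A and (11) give, for some $\xi<1$,
$$\sum_jF_t(up_j')-\sum_jF_t(up_j)=O\big(te^{\xi t/2}\sqrt{tJ}\big)=o(Jr).\tag{12}$$

Let $P'$ have parameters $s',c'$, with $s'$ convergent. Put $J'=(c'u)^{1/s'}$ and $I_t(s)=\int_0^\infty F_t(v^{-s})\,dv$. We claim
$$\Big|\sum_jF_t(up_j')-J'I_t(s')\Big|\le J'\omega(J')\Big(\int|\phi_Q|v^{-\rho}\,dv+o(1)\Big),\tag{13}$$
where $\phi_Q$ is formed with $\lim s'$.

Indeed, $F_t$ has uniformly bounded variation, so $\sum_jF_t((J'/j)^{s'})=J'I_t(s')+O(1)$. This error is negligible because $J'\omega(J')\to\infty$.

Next, $|xF_t'(x)|\le C\min(x,1)$, and $xF_t'(x)\to xQ(x)$ locally uniformly. By (3), replacing $(J'/j)^{s'}$ by $up_j'$ changes the $j$th term by at most $\omega(j)|xF_t'(x)|$, for an intermediate $x$. After division by $J'\omega(J')$, these bounds form a Riemann sum in $v=j/J'$. Potter's bounds dominate it by $C\min(v^{-3/4},v^{-s_-})$, and (13) follows.

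The same estimates hold for $F_t(\cdot/2)$, with $2^{-1/s}I_t(s)$ in place of $I_t(s)$ and a different constant in (13).

**Localisation.** Take $Q\ge0$ nonzero, so that $I_t\asymp1$. Equations (12) and (13), the latter applied to both $P$ and $P'$, first give $J'\asymp J$. They then give
$$\frac{J'I_t(s')}{JI_t(s)}=1+O(r),\qquad\frac{2^{-1/s'}J'I_t(s')}{2^{-1/s}JI_t(s)}=1+O(r).$$
So $s'-s=O(r)$. As $I_t$ is uniformly Lipschitz, also $J'/J=1+O(r)$.

Therefore, with $v=j/J$,
$$(J'/j)^{s'}=v^{-s}\exp\big(r(b_{0,n}+b_{1,n}\log v)\big),\qquad b_{1,n}=(s-s')/r,$$
where both coefficients are bounded. Let them converge to $(b_0',b_1')$. Dominated convergence gives, for every $Q\in\mathcal Q$,
$$\frac{J'I_t(s')-JI_t(s)}{Jr}\to\int\phi_Q(v)(b_0'+b_1'\log v)\,dv.$$

**Conclusion.** Do the same for a second sequence $P''$. By (12) and (13),
$$\Big|\int\phi_Q(v)\big(b_0'-b_0''+(b_1'-b_1'')\log v\big)\,dv\Big|\le2\int|\phi_Q|v^{-\rho}\,dv\qquad(Q\in\mathcal Q).$$
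Hence $|b_1'-b_1''|\le2\kappa$, as required. ∎

### 5.3 Lower bound

Write $s=s_0$. Fix $\gamma\in(0,1)$ and $(b_0,b_1)\in\gamma\mathcal E$ with $b_1=\gamma\kappa$. Put
$$g(v)=b_0+b_1\log v,\qquad\eta=\frac{1-\gamma}{20s}.$$
For $G\in\mathcal B$, let $\phi^G(v)=v^{-s}Q(v^{-s})$ with $Q=(xG)'$.

**Step 1: a nearly invisible perturbation.** Let $\mathcal H$ be the set of smooth functions $h$ on $(0,\infty)$ that vanish near $0$, equal $g$ for large $v$, and satisfy $|h-g|\le\gamma v^{-\rho}$. This set is convex, and it is nonempty because $g(v)=o(v^{-\rho})$ at zero. We claim that
$$\inf_{h\in\mathcal H}\int h\,\phi^G\le0\qquad(G\in\mathcal B).\tag{14}$$

Suppose first that $\int|\phi^G|v^{-\rho}<\infty$. Then (5) extends to $\phi^G$. To see this, note that $Q(z^2)$ has type at most $2$ and polynomial growth on the real axis. So $Q(\lambda x)\Theta(\epsilon^2\lambda x)\in\mathcal Q$ for $\lambda=(1+2\epsilon)^{-2}$. Insert this function in (5), change variables to remove $\lambda$, and let $\epsilon\to0$ by dominated convergence.

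Now choose $h\in\mathcal H$ so that $h-g$ tends almost everywhere to $-\gamma v^{-\rho}\operatorname{sgn}\phi^G$. Then $\int h\phi^G$ tends to
$$\int g\,\phi^G-\gamma\int|\phi^G|v^{-\rho}\le0.$$

If instead $\int|\phi^G|v^{-\rho}=\infty$, the divergence is at zero. Fix $h\in\mathcal H$, and an interval $(0,v_1)$ on which $h=0$ and $|g|\le\gamma v^{-\rho}/2$. We may add to $h$ any smooth function compactly supported in that interval and bounded by $\gamma v^{-\rho}/2$. So the infimum is $-\infty$. This proves (14).

The pairing $\int h\phi^G$ is bilinear. It is continuous in $G$ on the compact convex set $\mathcal B(1)$, because $h$ vanishes near zero. By the minimax theorem [F], there is a single $h\in\mathcal H$ with
$$\int h\,\phi^G<\eta\qquad\text{for all }G\in\mathcal B(1).\tag{15}$$
Fix it, and fix $v_0>0$ such that $h=0$ on $(0,v_0]$.

**Step 2: two indistinguishable populations.** Let $J$ and $r$ be the quantities in (4) for the pure Zipf law $j^{-s}/\zeta(s)$. Put $N=n(1+1/\log n)$ and $t=\zeta(s)J^s/N$. Then $t\sim\ell(J)$ and $Jr^2=e^{t+o(t)}$. Define
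$$X^\pm(y)=(y/J)^{-s}\exp\big(\pm rh(y/J)\big).$$
Their logarithmic derivatives with respect to $\log y$ are $-s+O(r)$, so they are decreasing for large $n$.

Start with species of sizes $X^\pm(j)$, $j\ge1$. The two lists agree for $j\le v_0J$. Let $A^\pm$ count the species with $j>v_0J$; their sizes are uniformly bounded.

Let $B$ count the common species with sizes in $[t,(\lceil t^2\rceil+1)t)$. The interval $[it,(i+1)t)$ contains at least $Jt^{-\sigma}(i^{-\sigma}-(i+1)^{-\sigma})-1$ of them. So $B$ is an $H$-background with $H=Jt^{-5}$, for large $n$.

Take $D=2Jr$ and $x_0=1$. Then $D^2/H=e^{t+o(t)}$. If $G_t\to G$ locally uniformly, the mean value theorem and convergence of Riemann sums give
$$\frac1D\int xG_t(x)\,d(A^+-A^-)\to\int h\,\phi^G.$$
By (15), Lemma C applies and supplies measures $V^\pm$.

Modify the two lists as follows. Replace the species of $B$ by a Poisson process with intensity $B$, and add an independent Poisson process with intensity $V^\pm$.

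The species with sizes in $[t,2t)$ give $m_k(B)\gtrsim Jt^{-\sigma}/k!$. By Lemma D, replacing the species of $A^\pm$ by a Poisson process as well would change the profile law by at most
$$\frac{Ct^\sigma}{J}\sum_{j>v_0J}\big(X^\pm(j)/t\big)^2=O(t^{\sigma-2})=o(1).$$
All other species are common to the two lists. By Lemma C, the two profile laws are therefore $o(1)$ apart.

**Step 3: both populations belong to the class.** Drop the superscript on $X^\pm$. Let $d(x)$ be the change made in Step 2 to the number of species of size at least $x$. It vanishes for $x>2t^3$.

By Kolmogorov's maximal inequality, randomising $B$ contributes $O_P(\sqrt J)=o_P(Jr/t^3)$ to $d(x)$, uniformly in $x$. The added species have sizes at least $1$. Their total size has mean at most $\eta D$ and variance at most $t^3\eta D=o(D^2)$. Hence, whp,
$$|d(x)|\le\frac{5\eta Jr}{\max(x,1)}\qquad\text{for all }x>0.$$

Let $\tilde x_j$ be the ranked modified sizes. Then $\tilde x_j\ge x$ exactly when $X^{-1}(x)+d(x)\ge j$.

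Put $v=j/J$ and $d_j=6\eta Jr\min(v^s,1)$, so that $d_j/j\le6\eta r\min(1,1/v)$. Uniformly for $v\le1$, we have $X(j\pm d_j)=v^{-s}(1+o(1))$. Thus $|d(X(j\pm d_j))|<d_j$ for all $j$, and so
$$X(j+d_j)\le\tilde x_j<X(j-d_j).$$
By monotonicity of $\omega$ and Potter's bounds, this gives
$$|\log\tilde x_j-\log X(j)|\le7s\eta r\min(1,1/v)\le14s\eta\,\omega(j).$$

We also have $r|h(v)-g(v)|\le(\gamma+o(1))\,\omega(j)$, uniformly in $j$:

- On compact ranges of $v$, use $\omega(Jv)/r\to v^{-\rho}$.
- For large $v$, the left side is zero.
- For small $v$, use $|h-g|=O(|\log v|)$ and $\omega(j)\gtrsim rv^{-\rho/2}$.

Since $\gamma+14s\eta<1$, whp
$$\big|\log\tilde x_j-\log\big(v^{-s}e^{\pm rg(v)}\big)\big|\le\omega(j)\qquad\text{for all }j.$$

The total size is $tN+O_P(Jt^3)=t\,(N+o_P(n/\log n))$, so the reduction in §2 applies. Whp the normalised distributions lie in $\mathcal Z$, with exponents $s\mp\gamma\kappa r$.

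Since $r\log n\to0$, their scale constants tend to $1/\zeta(s)$. Equation (4) and slow variation of $\ell$ then show that their rates are $(1+o(1))r$.

We have two asymptotically indistinguishable hypotheses whose exponents differ by $2\gamma\kappa r$. Taking $\gamma$ close to one proves the lower bound. ∎

## 6. Proofs of Corollaries 4 and 5

**Corollary 4.** Uniformly on $\mathcal Z$, as $M\to\infty$, a Riemann sum gives $EK_M\sim\Gamma(1-\sigma)(cM)^\sigma$. Also $\operatorname{Var}K_M\le EK_M$, because the occupancy indicators are negatively correlated. For $m\ge n$ it follows that
$$U_{n,m}=\Gamma(1-\sigma)\,c^\sigma\big((n+m)^\sigma-n^\sigma\big)(1+o_P(1)).$$
Use the plug-in form of [FN], $\hat U=K_n\big((1+m/n)^{1/\hat s}-1\big)$, with $\hat s$ from Theorem 3. It is consistent when $r_n\log m\to0$.

Conversely, the two hypotheses in §4 or §5.3 cannot be tested consistently. Both have $c\to1/\zeta(s_0)$, and their exponents differ by an amount of order $r_n$. So $\log U_{n,m}$ concentrates, under the two hypotheses, at values separated by at least a constant times $r_n\log m$, up to $o(1)$. If this does not tend to zero, a consistent predictor would give a consistent test along a subsequence. ∎

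**Corollary 5.** We use the following results of [FV], valid under (1). For both estimators, $n^{\sigma/2}(\hat\sigma-\sigma_n)$ has a nondegenerate centred normal limit. Here $\sigma_n\to\sigma$ is the zero of
$$E_n(z)=\int_0^n\alpha_P(n/y)\,k_z(y)\,dy,\qquad k_z(y)=e^{-y}\Big(\frac1z-\sum_{i\ge1}\frac{y^i}{i!\,(i-z)}\Big).$$
Moreover, $-E_n'\asymp n^\sigma$ near $\sigma$. For $\beta\in(0,1)$, the integral $\int_0^\infty y^{-\beta}k_z(y)\,dy$ is strictly decreasing in $z$ and vanishes at $z=\beta$. Note that $k_\sigma(y)=O(1/(1+y))$.

If $\rho>\frac12$, take the pure Zipf law. Then $\alpha_P(u)=(cu)^\sigma+O(1)$, so $E_n(\sigma)=O(\log n)$. The error is therefore of exact order $n^{-\sigma/2}$, which is polynomially larger than $r_n$.

If $\rho<\frac12$, take $p_j=cj^{-s}\exp(\omega_0j^{-\rho})$. With $\beta=\sigma(1-\rho)$,
$$\alpha_P(u)=(cu)^\sigma+(\sigma\omega_0+o(1))(cu)^\beta.$$
Dominated convergence gives $|E_n(\sigma)|\asymp n^\beta$. Hence $|\sigma_n-\sigma|\asymp n^{-\rho\sigma}$, which dominates $n^{-\sigma/2}$. The error exceeds $r_n$ by a factor of order $(\log n)^{\rho\sigma}$. ∎
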